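\documentclass[10pt,oneside,reqno]{amsart}

\usepackage[a4paper,left=30mm,right=30mm,top=25mm,bottom=30mm]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\FF}{\mathcal F}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Bir}{\operatorname{Bir}}
\newcommand{\Cr}{\operatorname{Cr}}
\newcommand{\Val}{\operatorname{Val}}
\newcommand{\vol}{\operatorname{vol}}
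\newcommand{\lct}{\operatorname{lct}}
\newcommand{\mult}{\operatorname{mult}}
\newcommand{\dv}{\operatorname{div}}

\title{Actions of large abelian groups on rationally connected varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let a finite abelian group $G$ act faithfully on a rationally connected
variety $X$ of dimension $n$, and let $d_1,\ldots,d_n$ be the $n$ largest
invariant factors of $G$. We prove that if $\sum 1/d_i\leq10^{-5}$, then
$X$ is $G$-birational to $\PP^n$ with a diagonal action. This threshold
does not depend on $n$, and it cannot be raised to $1/2$. For all large
$n$ and all $d\geq8n$, we show that $(\Z/d)^n$ has exactly one faithful
action on a rationally connected $n$-fold, up to birational conjugacy and
automorphisms of the group, and that $(\Z/d)^{n+1}$ has none. The linear
dependence on $n$ is optimal.
\end{abstract}

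\maketitle

\section{Introduction}

The ground field is $\C$. We write $\Bir(X)$ for the group of birational
self-maps of a variety $X$, and $\Cr_n(\C)=\Bir(\PP^n)$ for the Cremona
group. A sufficiently large finite abelian subgroup of $\Bir(X)$ can
determine a rationally connected variety $X$ together with the action.
In dimension three, Loginov found the following instance of this.

\begin{theorem}[{\cite[Theorem 1.3]{Lo1}}]
\label{thm-loginov}
A rationally connected threefold with a faithful action of
$G=(\Z/4)^4$ is $G$-birational to the Fermat quartic with its diagonal
action, up to an automorphism of $G$.
\end{theorem}

He deduced the list of all groups $(\Z/d)^r$ that act faithfully on
rationally connected threefolds, and later treated all finite abelian
groups. For such a group $G$, write
\[
 G\simeq\Z/d_1(G)\times\Z/d_2(G)\times\cdots,
 \qquad d_{i+1}(G)\mid d_i(G).
\]
Thus our invariant factors \emph{decrease}, and they equal $1$ for large $i$.

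\begin{theorem}[{\cite[Theorem 1.2]{Lo2}}]
\label{thm-complexity}
For $n\leq3$, a finite abelian group $G$ acts faithfully on some
rationally connected $n$-fold exactly when
$\sum_i(1-1/d_i(G))\leq n$.
\end{theorem}

In \cite{Lo2} the inequality is shown to be sufficient for all $n$, and
it is asked whether it is always necessary. A positive answer would
exclude $(\Z/d)^{n+1}$ as soon as $d>n+1$. For prime $d$ this is a
theorem of Xu \cite{Xu2}, and the sharp bound for the rank of an abelian
$p$-group is due to Koll\'ar and Zhuang \cite{KZ}. These results come
from congruences, which treat one prime at a time. As for the variety
itself, Xu \cite{Xu1} proved that an action of $(\Z/p)^n$ forces
rationality if the prime $p$ is large enough. Moraga showed that large
abelian groups of rank $n$ force Fano type varieties to be birationally
toric, see \cite[Section~8]{Mo}. In both cases the threshold is an
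unspecified function of $n$.

We obtain thresholds of the optimal order in every dimension, for groups
of arbitrary order.

\begin{definition}
A collection of positive real numbers $a_1,\ldots,a_n$ is
\emph{admissible} if
\[
 \text{(A)}\quad\frac1{a_1}+\cdots+\frac1{a_n}\leq10^{-5}
 \qquad\text{or}\qquad
 \text{(B)}\quad\min_i a_i\geq\max\{8n,10^{12}\}.
\]
A finite abelian group $G\subset\Bir(X)$ is \emph{linearizable} if
$\C(X)=\C(y_1,\ldots,y_n)$, where $n=\dim X$ and the $y_i$ are
$G$-semi-invariant. In other words, $X$ is $G$-birational to $\PP^n$
with a diagonal action.
\end{definition}

Here is the main theorem.

\begin{theorem}
\label{thm-main}
Let $X$ be a rationally connected variety of dimension $n$ and let
$G\subset\Bir(X)$ be a finite abelian group.
\begin{enumerate}
\item If $d_1(G),\ldots,d_n(G)$ is admissible, then $G$ is linearizable.
In particular, $X$ is rational and $G$ is generated by $n$ elements.
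\item More generally, let $b_1,\ldots,b_n$ be any admissible collection
with $b_i\geq d_i(G)$ for all $i\leq n$. Then
\[
 |G|\leq b_1\cdots b_n,
\]
and if equality holds, then $G$ is linearizable.
\end{enumerate}
\end{theorem}

Put $d(n)=\min\bigl\{10^5n,\ \max\{8n,10^{12}\}\bigr\}$, so that
$d(n)=8n$ for all large $n$. The \emph{standard} action of $(\Z/d)^n$ on
$\PP^n$ multiplies the affine coordinates by $d$-th roots of unity. The
next statement is a counterpart of Theorem~\ref{thm-loginov} in every
dimension.

\begin{corollary}
\label{cor-unique}
Let $d\geq d(n)$, and let $G=(\Z/d)^n\subset\Bir(X)$, where $X$ is a
rationally connected $n$-fold. Then there are $\alpha\in\Aut(G)$ and a
birational map $\varphi\colon X\dashrightarrow\PP^n$ with
$\varphi\circ g=\alpha(g)\circ\varphi$ for all $g\in G$, the action on
$\PP^n$ being standard. In particular, all subgroups of $\Cr_n(\C)$
isomorphic to $(\Z/d)^n$ are conjugate.
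\end{corollary}

\begin{corollary}
\label{cor-bounds}
A finite abelian group $G$ acting faithfully on a rationally connected
$n$-fold satisfies
\[
 |G|\leq\max\{\exp G,\ d(n)\}^n .
\]
For $d\geq d(n)$, the group $(\Z/d)^r$ acts faithfully on a rationally
connected $n$-fold if and only if it embeds into $\Cr_n(\C)$, if and
only if $r\leq n$.
\end{corollary}

These statements are optimal up to the values of the absolute constants.

\begin{example}
The smooth Fano $n$-fold
$\{y^2=x_0^{2n}+\cdots+x_n^{2n}\}\subset\PP(1,\ldots,1,n)$ has a
faithful action of $(\Z/2n)^n\times\Z/2$. Hence in
Theorem~\ref{thm-main} one can replace neither $10^{-5}$ by $1/2$, nor
$8n$ by $2n$. The Fermat hypersurface of degree $n+1$ in $\PP^{n+1}$ has
a faithful action of $(\Z/(n+1))^{n+1}$. Hence the last assertion of
Corollary~\ref{cor-bounds} fails for $d=n+1$.
\end{example}

Thus for large $n$ the greatest $d$ such that $(\Z/d)^{n+1}$ acts
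faithfully on a rationally connected $n$-fold lies between $n+1$ and
$8n$. We do not prove that it equals $n+1$, and we do not answer the
question of \cite{Lo2} in full.

The proof compares two estimates for the least normalized volume $\beta$
of a fiber of an equivariant fibration. First, if $\beta$ is large, then
all characters of every cyclic subgroup occur in a small multiple of the
anticanonical class. Second, these characters make Newton--Okounkov
bodies on the quotient wide in all lattice directions, which bounds
$\beta$ from below. Together they give $\beta>\beta$, unless there is an
equivariant fibration by rational curves.

The first estimate relies on existing ideas. The functional minimized in
Section~\ref{sec-centers} is a finite-level version of the $H$-invariant
of K-stability, whose minimizer is unique by convexity \cite{HL,BLXZ}.
To the best of our knowledge, the use of such a functional together with
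the Brunn--Minkowski inequality to control log canonical centers goes
back to the work on Fujita's freeness conjecture \cite{OAI}. See
\cite{Han} for a linear bound in that problem, and \cite{Flat} for the
parallel results on convex bodies. We need the centers to form an
\emph{equivariant fibration}, and we prove this version in full. Cutting
down centers is the method of Angehrn and Siu \cite{AS}.

\textbf{Organization of the paper.}
Section~\ref{sec-prelim} contains auxiliary facts on fibrations, log
canonical centers and convex bodies. In Section~\ref{sec-centers} we
construct equivariant fibrations by log canonical centers of bounded
volume. Section~\ref{sec-curves} carries out the comparison described
above. Theorem~\ref{thm-main} and its corollaries are deduced by
induction in Section~\ref{sec-proofs}.

\section{Preliminaries}
\label{sec-prelim}

For singularities of pairs we refer to \cite{KM}, and for multiplier
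ideals to \cite{La}.

\subsection{Equivariant fibrations}
\label{subsec-fibrations}
Let a finite abelian group $G$ act on a projective variety $X$. A
\emph{$G$-fibration} is a dominant equivariant rational map
$X\dashrightarrow B$ with irreducible general fiber. The cases
$\dim B=0$ and $B=X$ are allowed. By its \emph{fiber} $V$ we always mean
the closure in $X$ of a very general fiber. Another $G$-fibration is
\emph{finer} if its fibers lie in those of the given one. By Stein
factorization, the components of the general fibers of any equivariant
rational map form a $G$-fibration.

Suppose that the action on $X$ is faithful. The stabilizer $G_V$ of $V$
is the kernel of the action on $B$, and it acts faithfully on $V$. For a
subgroup $H\subset G$, the $G$-fibrations of $X$ correspond to those of
$X/H$. The fiber $\overline V\subset X/H$ is the image of $V$, and
$V\to\overline V$ has degree $|H\cap G_V|$.

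\subsection{Valuations}
By a \emph{valuation} on a variety $V$ we mean a real quasi-monomial
valuation $v$ of $\C(V)$, possibly trivial, whose center meets the
smooth locus, see \cite{JM}. Centers are regarded as closed
subvarieties, and $A(v)$ is the log discrepancy. For a smooth point $x$,
let $\Val_x$ be the set of valuations whose center \emph{contains} $x$.
A pair $(V,D)$ is lc at $x$ if and only if $v(D)\leq A(v)$ for all
$v\in\Val_x$. Since $\lct_x(f)\geq1/\mult_xf$, we have
\begin{equation}
\label{eq-izumi}
 v(f)\leq A(v)\mult_x f
 \qquad\text{for }v\in\Val_x,\quad 0\neq f\in\mathcal O_{V,x}.
\end{equation}

\begin{lemma}
\label{lem-duality}
Let $f_1,\ldots,f_N\in\mathcal O_{V,x}$ be nonzero. Let $\Pi$ be the set
of $p\in\R_{\geq0}^N$ such that $(V,\sum p_i\dv f_i)$ is lc at $x$. Then
for every $\lambda\in\R_{\geq0}^N$,
\[
 \inf\{A(v)\mid v\in\Val_x,\ v(f_i)\geq\lambda_i\text{ for all }i\}
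 =\sup_{p\in\Pi}\sum p_i\lambda_i .
\]
The infimum is attained if it is finite.
\end{lemma}

\begin{proof}
If $\lambda_i>0$ for some unit $f_i$, both sides are infinite. Indices
with $\lambda_i=0$ can be discarded. So assume that $\lambda_i>0$ and
$f_i(x)=0$ for all $i$.

Retracting $v$ to a monomial valuation on a fixed log resolution of
$\prod f_i$ preserves all $v(f_i)$, does not increase $A(v)$, and can
only enlarge the center \cite{JM}. The left side is therefore the
minimum of a nonnegative piecewise linear function on a finite union of
polyhedra.

The inequality $\geq$ is clear. Both sides are monotone and homogeneous
in $\lambda$, so for the converse we may assume $\lambda_i=1/q_i$ with
$q_i\in\Z_{>0}$. The left side is then $\lct_x(\mathfrak a)$, where
$\mathfrak a=(f_1^{q_1},\ldots,f_N^{q_N})$. The summation formula
\cite[Corollary~2]{JowMiller} states that
\[
 \mathcal J(\mathfrak a^t)=\sum_{t_1+\cdots+t_N=t}
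 \mathcal J\Bigl(\sum t_iq_i\dv f_i\Bigr).
\]
For $t<\lct_x(\mathfrak a)$ one of the summands is trivial at $x$. Then
$p=(t_iq_i)$ lies in $\Pi$ and $\sum p_i\lambda_i=t$.
\end{proof}

\subsection{Log canonical centers}
Let $L$ be an ample $\Q$-Cartier divisor on a projective variety $V$.

\begin{definition}
A \emph{divisor of cost $c$} is a finite sum $D=\sum p_i\dv s_i$, where
$p_i\in\R_{\geq0}$, each $m_iL$ is Cartier, $0\ne s_i\in H^0(V,m_iL)$,
and $\sum p_im_i\leq c$. A subvariety $Z$ meeting the smooth locus is a
\emph{center of $D$} if $(V,D)$ is lc at the generic point of $Z$ and
$v(D)=A(v)$ for some valuation $v$ with center $Z$. We then call $Z$ a
\emph{center of cost $c$}.
\end{definition}

Thus $Z=V$, or $Z$ is an lc center in the usual sense. A given divisor
has finitely many centers. If $V$ is a curve, Riemann--Roch shows that
any $q$ smooth points are centers of one divisor of cost
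$q/\deg L+\varepsilon$, for every $\varepsilon>0$.

\begin{lemma}
\label{lem-transitive}
Let $Z\subset V$ be a center of cost $c$. There is a dense open set
$Z^\circ\subset Z$ with the following property. If $Z_1,\ldots,Z_q$ meet
$Z^\circ$ and are centers of one divisor $D'$ of cost $c'$ on $Z$, then
they are centers of one divisor of cost $c+c'$ on $V$.
\end{lemma}

\begin{proof}
We may assume that $Z\neq V$. Let $Z$ be a center of $D$, and put
$k=\dim Z$. Take a log resolution $\widetilde V\to V$ of $D$ whose snc
divisor has a component $E$ which is an lc place with center $Z$. Choose
a rational map $\rho\colon V\dashrightarrow\mathbb A^k$ which is defined
at the generic point of $Z$ and dominant on $Z$. By generic smoothness
there is a smooth open set $V^\circ$ meeting $Z$ over which $(V,D)$ is
lc, $\rho$ is regular, $\rho|_Z$ is \'etale, and $\widetilde V$ and all
strata of its snc divisor are smooth over $\mathbb A^k$. Put
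$Z^\circ=Z\cap V^\circ$.

\'Etale locally at a general point $x\in Z_j$, we may regard $\rho$ as a
retraction $V\to Z$. The base change of $\widetilde V\to Z$ along a log
resolution of $(Z,D')$ is a log resolution of $D+\rho^*D'$. It shows
that $(V,D+\rho^*D')$ is lc at $x$. Moreover, let $E'$ be an lc place of
$D'$ with center $Z_j$. For every $\varepsilon>0$, a monomial valuation
$w$ with weights $1$ and $\varepsilon$ on the preimages of $E$ and $E'$
is an lc place with center $Z_j$. (If $Z_j=Z$, take
$w=\operatorname{ord}_E$.)

Write $D'=\sum p_i\dv s_i$ with $s_i\in H^0(Z,m_iL)$. Let
$\mathfrak a_i\subset\mathcal O_V$ be the ideal of the subscheme
$\{s_i=0\}\subset Z$. After replacing the $s_i$ by high powers and
rescaling the $p_i$, the sheaves $\mathfrak a_i(m_iL)$ are globally
generated. Near $x$ we have $\mathfrak a_i=I_Z+(\rho^*s_i)$, so
$(V,D\cdot\prod\mathfrak a_i^{p_i})$ is lc at $x$. Since $w(I_Z)\geq1$,
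we have $w(\mathfrak a_i)=w(\rho^*s_i)$ for small $\varepsilon$. Hence
$w$ is an lc place of this pair too. It remains to replace each
$\mathfrak a_i$ by the average of the divisors of many general sections
of $\mathfrak a_i(m_iL)$.
\end{proof}

In the next two lemmas $F$ is a klt Fano variety and $L=-K_F$.

\begin{lemma}
\label{lem-nadel}
Let distinct points $x_1,\ldots,x_q\in F$ be centers of one divisor $D$
of cost $c$. For every integer $j>c-1$, the sections of $-jK_F$ take
arbitrary prescribed values at $x_1,\ldots,x_q$.
\end{lemma}

\begin{proof}
Let $\mathfrak m$ be the ideal of these points, and let
$\mathfrak m(lL)$ be globally generated. Choose $\eta>0$ with
$c+\eta l<j+1$, and then $0<\varepsilon\ll\eta$. Each $x_i$ is an
isolated point of the non-klt locus of
$(1-\varepsilon)D\cdot\mathfrak m^\eta$. Let
$\mu\colon\widetilde F\to F$ be a resolution which is an isomorphism
over the smooth locus. By Nadel vanishing, the sections of
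$K_{\widetilde F}+\lceil(j+1)\mu^*L\rceil$ take arbitrary values at the
$x_i$. They push forward to sections of $-jK_F$.
\end{proof}

\begin{lemma}
\label{lem-curve}
Let a non-rational curve $C\subset F$ be a center of cost $c$. Let
$H\subset\Aut(F)$ be a finite cyclic group which preserves $C$ and acts
faithfully on it. Then $|H|\leq2c\,(L\cdot C)+6$.
\end{lemma}

\begin{proof}
Let $C$ be a center of $D$, and let $g$ be the genus of its
normalization $\widetilde C$. By adjunction for lc centers
\cite[Theorem~1.2]{FH}, the pullback of $K_F+D$ to $\widetilde C$ is the
sum of $K_{\widetilde C}$, an effective divisor and a nef divisor. Hence
$2g-2\leq c\,(L\cdot C)$. If $g\geq2$, we conclude by Wiman's bound
$|H|\leq4g+2$, see \cite{Har}.

Let $g=1$ and $|H|>6$. Then $H$ acts on $\widetilde C$ by translations.
Put $j=\lfloor c+2/(L\cdot C)\rfloor$. By Lemmas~\ref{lem-transitive}
and~\ref{lem-nadel}, the system $|-jK_F|$ separates two general points
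of $C$. So the ratio of some two $H$-eigensections of $-jK_F$ is a
nonconstant function on $\widetilde C$, of degree at most
$j\,(L\cdot C)$. Its zeros contain a free $H$-orbit. Thus
$|H|\leq c\,(L\cdot C)+2$.
\end{proof}

\subsection{Volume and lattice width}
The \emph{width} of a convex body $\Delta$ in the direction of a linear
form $u$ is $\max_\Delta u-\min_\Delta u$.

\begin{lemma}[cf. \cite{ABT}]
\label{lem-width}
If a convex body $\Delta\subset\R^k$ has width at least $w$ in the
direction of every nonzero integral linear form, then
$(k!\vol\Delta)^{1/k}\geq\pi w/8$.
\end{lemma}

\begin{proof}
Let $w=1$ and $K=\Delta-\Delta$. The polar body $K^\circ$ has no nonzero
interior lattice points, so $\vol K^\circ\leq2^k$ by Minkowski's
theorem. Now apply Kuperberg's inequality
$\vol K\cdot\vol K^\circ\geq\pi^k/k!$ \cite{Ku} and the
Rogers--Shephard inequality $\vol K\leq\binom{2k}{k}\vol\Delta$
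\cite{RS}.
\end{proof}

\section{Fibrations by log canonical centers}
\label{sec-centers}

Let $G$ act on a projective variety $Y$. Let $L$ be an ample
$\Q$-Cartier divisor on $Y$, some multiple of which is $G$-linearized.

\begin{proposition}
\label{prop-center}
Consider a $G$-fibration of $Y$ with fiber $V$ of dimension $r\geq1$,
and let $c>0$ be rational. There is a finer $G$-fibration whose fiber
$Z$ is a center of cost $c$ in $V$, and such that $k=\dim Z$ satisfies
\begin{equation}
\label{eq-center}
 k=0\qquad\text{or}\qquad c\,(L^k\cdot Z)^{1/k}\leq(1+1/k)\,r .
\end{equation}
\end{proposition}

The case $Z=V$ is allowed. For the proof we rescale $L$ so that $c=1$.
Fix $l$ such that $lL$ is very ample and linearized. In this section
$m$, $m'$ and $j$ denote positive multiples of $l$.

\subsection{The optimal filtration}
Let $Y^\circ$ be an invariant dense open set on which the fibration is a
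smooth morphism with irreducible fibers. For $x\in Y^\circ$, let $V$ be
the closure of the fiber through $x$. Let $W_m$ be the image of
$H^0(Y,mL)$ in $H^0(V,mL)$. All valuations are taken on $V$.

A basis $s=(s_i)$ of $W_m$ with weights $\lambda_i\geq0$ defines a
filtration $\FF^t=\langle s_i\mid\lambda_i\geq t\rangle$. Put
\begin{align*}
 a_x(\FF)&=\inf\{A(v)\mid v\in\Val_x,\ v(s_i)\geq m\lambda_i
 \text{ for all }i\},\\
 \Phi_x(\FF)&=a_x(\FF)+\log\Bigl(m^{-r}\sum_ie^{-\lambda_i}\Bigr).
\end{align*}
Both numbers depend only on $\FF$. Let
$\phi_m(x)=\inf_{\FF}\Phi_x(\FF)$.

For a valuation $v$, let $\Sigma_m(v)$ be the minimum of
$\sum e^{-v(s_i)/m}$ over all bases of $W_m$. It is attained by every
basis adapted to the filtration given by $v$. From the definitions,
\begin{equation}
\label{eq-competitor}
 \phi_m(x)\leq A(v)+\log\bigl(m^{-r}\Sigma_m(v)\bigr)
 \qquad\text{for all }v\in\Val_x .
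\end{equation}

\begin{lemma}
\label{lem-optimal}
The function $\Phi_x$ has a unique minimizer $\FF_x$. If $(s,\lambda)$
defines $\FF_x$, then the divisor
\[
 D=\frac1m\sum_ip_i\dv s_i,\qquad
 p_i=\frac{e^{-\lambda_i}}{\sum_{i'}e^{-\lambda_{i'}}},
\]
has cost $1$, and $(V,D)$ is lc at $x$. Every valuation $v$ attaining
$a_x(\FF_x)$ satisfies $v(D)=A(v)$ and gives equality in
\eqref{eq-competitor}.
\end{lemma}

\begin{proof}
Let $\Pi(x,s)$ be the set attached to the $s_i$ in
Lemma~\ref{lem-duality}. For a fixed basis, $a_x$ is $m$ times the
support function of $\Pi(x,s)$. Hence it is sublinear and lower
semicontinuous in $\lambda$. It tends to infinity with $\lambda$,
because $\Pi(x,s)$ contains all small $p$. Some $s_i$ does not vanish at
$x$, so $a_x$ is finite only if $\min\lambda_i=0$. Thus $\Phi_x$ attains
its minimum for each basis. By log resolution in families and noetherian
induction, $\Pi(x,s)$ takes finitely many values, each on a
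constructible set of pairs $(x,s)$. Hence a minimizer exists.

Any two filtrations have a common adapted basis. The function
$\log\sum e^{-\lambda_i}$ is strictly convex except in the direction
$(1,\ldots,1)$. So the weight vectors of two minimizers in a common
basis differ by a constant. Both have least entry $0$, and hence they
coincide.

Let $w\in\Val_x$ and $\mu_i=w(s_i)/m$. By sublinearity, replacing
$\lambda$ with $\lambda+\varepsilon\mu$ increases $a_x$ by at most
$\varepsilon A(w)$. Minimality gives $A(w)\geq\sum p_i\mu_i=w(D)$, so
$(V,D)$ is lc at $x$. Replacing $\lambda$ with
$(1\pm\varepsilon)\lambda$ gives $a_x(\FF_x)=\sum p_i\lambda_i$. If $v$
attains $a_x(\FF_x)$, we get $A(v)=\sum p_i\lambda_i\leq v(D)$, and so
$A(v)=v(D)$. Finally, $\Sigma_m(v)\leq\sum e^{-\lambda_i}$, which forces
equality in \eqref{eq-competitor}.
\end{proof}

\begin{lemma}
\label{lem-fibration}
For each $m$, the function $\phi_m(x)$ equals a constant $\phi_m$ on a
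dense open set $U_m\subset Y^\circ$. There is a finer $G$-fibration
whose fiber $Z_m$ is a center of cost $1$ in $V$, and is the center of a
valuation $v_m$ with
\begin{equation}
\label{eq-optimal}
 \phi_m=A(v_m)+\log\bigl(m^{-r}\Sigma_m(v_m)\bigr).
\end{equation}
\end{lemma}

\begin{proof}
For a fixed basis, the minimum of $\Phi_x$ and the minimizing weights
depend only on $\Pi(x,s)$. Hence $\phi_m(x)$ and the weights of $\FF_x$
are constructible functions of $x$. Taking preimages, we view $\FF_x$ as
a flag in $H^0(Y,mL)$. The graph of $x\mapsto\FF_x$ is constructible
too. So there is an invariant dense open set $U_m$ on which $\phi_m(x)$
and the weights are constant and $x\mapsto\FF_x$ is a morphism. By
uniqueness, this morphism is equivariant. The components of the sets
\[
 T=\{y\in V\cap U_m\mid\FF_y=\FF_x\}
\]
therefore form a finer $G$-fibration.

Fix a divisor $D$ attached to $\FF_x$ by Lemma~\ref{lem-optimal}. For
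$y\in T$, choose a valuation attaining $a_y(\FF_x)$, and let $Z(y)\ni y$
be its center. If $z\in Z(y)\cap U_m$, this valuation lies in $\Val_z$.
Then $\Phi_z(\FF_x)\leq\phi_m$, so $\FF_z=\FF_x$ by uniqueness. Thus $T$
is the union of the sets $Z(y)\cap U_m$. All the $Z(y)$ are centers of
$D$, so there are only finitely many of them. Hence the closure of each
component of $T$ is one of the $Z(y)$.
\end{proof}

From now on $x$ is a very general point. Thus $x\in U_m$ for all $m$,
and we take $Z_m$ to pass through $x$.

\begin{lemma}
\label{lem-bounded}
The sequence $\phi_m$ is bounded.
\end{lemma}

\begin{proof}
The trivial valuation in \eqref{eq-competitor} gives an upper bound. Put
$M=\max\{A(v_m),l\}$. By \eqref{eq-izumi}, a section with $v_m(s)>m$ has
multiplicity greater than $m/M$ at $x$. The space $W_m$ separates jets
of order $m/l$ at $x$. So these sections form a subspace of codimension
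at least $(m/M)^r/r!$. Then \eqref{eq-optimal} gives
$\phi_m\geq A(v_m)-r\log M-\log r!-1$, which is bounded below.
\end{proof}

\subsection{The volume of the center}

\begin{proof}[Proof of Proposition~\ref{prop-center}]
Suppose that \eqref{eq-center} fails for every $Z_m$. Let $m$ run over a
sequence along which $\phi_m$ tends to the lower limit of the whole
sequence and $k=\dim Z_m\geq1$ is constant. The degrees
$(lL)^k\cdot Z_m$ are integers. So there are an integer $\delta$ and a
real number $b$, independent of $m$, such that
\[
 (lL)^k\cdot Z_m\geq\delta,\qquad \delta^{1/k}/l>b>(1+1/k)\,r .
\]
For general sections $x_0,\ldots,x_{k+1}$ of $lL$, the elements
$1,x_{k+1},\ldots,x_{k+1}^{\delta-1}$ are linearly independent over
$\C[x_0,\ldots,x_k]$ on $Z_m$. Hence there is $j_0$, independent of $m$,
such that
\begin{equation}
\label{eq-hilbert}
 \dim(W_j|_{Z_m})\geq(bj)^k/k!\qquad\text{for }j\geq j_0 .
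\end{equation}

\emph{Step 1: leading exponents.}
Write $v=v_m$ and $Z=Z_m$. Take a log resolution of $V$ on which $v$ is
monomial, with positive weights on local equations $z=(z_i)$ of a
stratum $E$. If $v$ is trivial, then $E$ is the whole resolution. Let
$\widetilde y\in E$ be a general point and let $y\in Z\cap U_m$ be its
image. Choose $\sigma_0,\ldots,\sigma_k\in W_l$ with $\sigma_0(y)\neq0$
such that the functions $t_i=\sigma_i/\sigma_0$ restrict to local
coordinates on $Z$ centered at $y$. The map $E\to Z$ is smooth at
$\widetilde y$, so we can complete $(z,t)$ to local coordinates
$(z,t,u)$ there.

Expand $s/\sigma_0^{j/l}$, for $s\in W_j$, as a power series. Order the
monomials $z^\alpha t^\omega u^\kappa$ first by $v(z^\alpha)$, then by
$|\omega|=\sum\omega_i$, and then lexicographically. The \emph{leading
exponent} of $s\neq0$ is that of its least monomial. Leading exponents
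add under multiplication. A basis with distinct leading exponents is
adapted to $v$.

For $\xi=(\alpha,\kappa)$, put $\lambda(\xi)=v(z^\alpha)/m$. Let
$S_j(\xi)\subset\Z_{\geq0}^k$ be the set of $\omega$ such that
$(\alpha,\omega,\kappa)$ is a leading exponent in $W_j$. Then
\[
 \Sigma_m(v)=\sum_\xi|S_m(\xi)|\,e^{-\lambda(\xi)} .
\]
If $s|_Z\neq0$, the terms of $s$ not involving $z$ form the expansion of
$s|_Z$, which depends only on $t$. So $|S_j(0)|=\dim(W_j|_Z)$. Also,
$S_{kl}(0)\supset\{0,1\}^k$. Put
\[
 \theta(\xi)=\frac1m\bigl(k!\,|S_m(\xi)|\bigr)^{1/k}.
\]
Let $\EE$ denote the average over $\xi$ with weights proportional to
$|S_m(\xi)|e^{-\lambda(\xi)}$.

\emph{Step 2: moving the center to a point.}
Let $w_\varepsilon$ be the monomial valuation with the same weights as
$v$ on $z$, and with weight $\varepsilon>0$ on each $t_i$. Its center is
$y$, and $A(w_\varepsilon)=A(v)+k\varepsilon$. For small $\varepsilon$,
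its values on a fixed basis of $W_m$ with distinct leading exponents are
$m\lambda(\xi)+\varepsilon|\omega|$. As $y\in U_m$, inequality
\eqref{eq-competitor} gives
\[
 \phi_m\leq A(v)+k\varepsilon+\log\Bigl(m^{-r}\sum_\xi
 \sum_{\omega\in S_m(\xi)}e^{-\lambda(\xi)-\varepsilon|\omega|/m}\Bigr).
\]
By \eqref{eq-optimal}, equality holds at $\varepsilon=0$.
Differentiating, we see that the weighted average of $|\omega|$ is at
most $km$.

Among subsets of $\R_{\geq0}^k$ of given volume, a simplex
$\{|\omega|\leq\mathrm{const}\}$ minimizes the mean of $|\omega|$. Apply
this to $S_m(\xi)+[0,1]^k$. It shows that the mean of $|\omega|$ on
$S_m(\xi)$ is at least $\frac k{k+1}m\theta(\xi)-\frac k2$. Therefore
\begin{equation}
\label{eq-upper}
 \limsup\EE\,\theta\leq k+1 .
\end{equation}

\emph{Step 3: comparison with a lower level.}
Fix $0<\eta<1$ and choose $m'$ with $m'/m\to1-\eta$. Put $j=m-m'-kl$.
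Then
\[
 S_m(\xi)\supset S_{m'}(\xi)+S_j(0)+\{0,1\}^k .
\]
Suppose that $S_{m'}(\xi)$ is nonempty. The Brunn--Minkowski inequality
for $S_{m'}(\xi)+[0,1]^k$ and $S_j(0)+[0,1]^k$ gives
\[
 |S_m(\xi)|^{1/k}\geq|S_{m'}(\xi)|^{1/k}+|S_j(0)|^{1/k}.
\]
We may choose $m'$ so that $j\geq\eta m$. For large $m$,
\eqref{eq-hilbert} then yields
\[
 |S_{m'}(\xi)|\leq|S_m(\xi)|\,\psi(\theta(\xi)),
 \qquad\text{where }\ \psi(\theta)=\max\{0,\,1-\eta b/\theta\}^k .
\]
Apply \eqref{eq-competitor} at level $m'$ to the valuation
$(m'/m)v\in\Val_x$, whose log discrepancy is at most $A(v)$. Together
with \eqref{eq-optimal}, this gives
\[
 \phi_{m'}\leq\phi_m+r\log(m/m')+\log\EE\,\psi(\theta).
\]
By Lemma~\ref{lem-bounded} and the choice of the sequence,
$\liminf(\phi_{m'}-\phi_m)\geq0$. Hence
\begin{equation}
\label{eq-lower}
 \liminf\EE\,\psi(\theta)\geq(1-\eta)^r .
\end{equation}

\emph{Step 4: conclusion.}
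The function $\psi$ is nondecreasing. It is concave for
$\theta\geq\theta_0=(k+1)\eta b/2$, and
$\psi(\theta_0)=\bigl(\frac{k-1}{k+1}\bigr)^k<\frac12$. For small
$\eta$, its tangent line at $\theta=k+1$ has positive slope and exceeds
$1/2$ at $\theta=0$. So this line lies above the graph of $\psi$ on
$(0,\infty)$. Now \eqref{eq-upper} and \eqref{eq-lower} imply
\[
 \Bigl(1-\frac{\eta b}{k+1}\Bigr)^k\geq(1-\eta)^r
\]
for all small $\eta$. Letting $\eta\to0$, we get $b\leq(1+1/k)r$. This
contradicts the choice of $b$.
\end{proof}

\section{Fibrations by rational curves}
\label{sec-curves}

\begin{proposition}
\label{prop-rational}
Let a finite abelian group $G$ act faithfully on a rationally connected
projective variety $X$ of dimension $n\geq1$. Let $a_1\leq\cdots\leq a_n$
be admissible. Assume that for every $G$-fibration with fiber $V$ of
dimension $k\geq1$, and every cyclic subgroup $H\subset G_V$, one has
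\begin{equation}
\label{eq-large}
 |G_V|\geq a_1\cdots a_k,\qquad [G_V:H]\geq a_1\cdots a_{k-1}.
\end{equation}
Then $X$ has a $G$-fibration whose fiber is a rational curve.
\end{proposition}

The proof occupies this section. Assume that there is no such fibration.
In particular, $n\geq2$.

The statement is birational. By the equivariant minimal model program
\cite{BCHM,Pr}, we may assume that $X$ is terminal and has a $G$-Mori
fiber space structure $X\to S$. Its fiber $F$ is a terminal Fano variety
of positive dimension. Let $L$ be the sum of $-K_X$ and the pullback of
a sufficiently ample invariant divisor on $S$. Then $L$ is ample and
$L|_F=-K_F$. Put
\[
 \beta=\inf_V\left(\frac{L^k\cdot V}{|G_V|}\right)^{1/k},
 \qquad k=\dim V\geq1,
\]
where the infimum is over all $G$-fibrations finer than $X\to S$. Some
multiple $lL$ is the pullback of an ample Cartier divisor on $X/G$.
Hence $\beta\geq1/l>0$.

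\subsection{A numerical lemma}

\begin{lemma}
\label{lem-numerical}
There are integers $n+1=k_0>k_1>\cdots>k_t=2$ such that
\[
 \Gamma=\frac{3\gamma+2a_1^{-1/2}}{1-a_1^{-1/2}}<\frac\pi8,
 \qquad\text{where}\quad
 \gamma=\sum_{i=1}^t\frac{(1+1/k_i)\,k_{i-1}}{(a_1\cdots a_{k_i-1})^{1/k_i}} .
\]
\end{lemma}

\begin{proof}
In case (A), let $k_1,\ldots,k_t$ be the powers of two in $[2,n]$, so
that $k_{i-1}\leq2k_i$. Put $a_0=10^5\leq a_1$ and
$q_k=(a_0\cdots a_{k-1})^{-1/k}$. The sequence $q_k$ is nonincreasing.
By Carleman's inequality,
\[
 \sum_{k=1}^nq_k\leq e\sum_{i=0}^{n-1}\frac1{a_i}\leq\frac{2e}{a_0}.
\]
For even $k$ we have $kq_k\leq2\sum_{k/2<i\leq k}q_i$. Therefore
\[
 \gamma\leq3\sqrt{a_0}\sum_{i=1}^tk_iq_{k_i}
 \leq\frac{12e}{\sqrt{a_0}}<0.104,
\]
and $\Gamma<0.32$.

In case (B), put $k=\lfloor a_1^{1/4}\rfloor\geq1000$. Take the sequence
$(n+1,k,2)$ if $n\geq k$, and $(n+1,2)$ otherwise. Since
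$a_1^{1/k}\leq(k+1)^{4/k}<1.0281$, we get
\[
 \gamma\leq\Bigl(1+\frac1k\Bigr)\frac{n+1}{a_1}\,a_1^{1/k}
 +\frac{3k}{2\sqrt{a_1}}
 \leq1.001\cdot0.1251\cdot1.0281+0.0015<0.1303 .
\]
Thus $\Gamma<0.391<\pi/8$.
\end{proof}

\subsection{Characters of cyclic subgroups}

\begin{lemma}
\label{lem-characters}
Let $H\subset G_F$ be cyclic of order $h\geq2$. There is a positive
integer
\[
 \tau_H\leq\Bigl(1-\frac1h\Bigr)\frac\Gamma\beta
\]
such that every character of $H$ occurs in $H^0(F,-jK_F)$ for all
$j\geq\tau_H$.
\end{lemma}

\begin{proof}
Let $\overline L$ be the $\Q$-divisor on $Y=X/H$ whose pullback is $L$.
Let $\overline V\subset\overline F$ be the fiber of a finer
$G$-fibration of $Y$, of dimension $k\geq1$. By
Section~\ref{subsec-fibrations} and \eqref{eq-large},
\[
 (\overline L^k\cdot\overline V)^{1/k}
 =\Bigl(\frac{L^k\cdot V}{|H\cap G_V|}\Bigr)^{1/k}
 \geq\beta_k,\qquad\text{where }\
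 \beta_k=\beta\,(a_1\cdots a_{k-1})^{1/k}.
\]
The sequence $\beta_k$ is nondecreasing.

Suppose that a fiber has dimension $r$ with $k_i\leq r<k_{i-1}$. Apply
Proposition~\ref{prop-center} with a rational number $c$ such that
\[
 (1+1/k_i)\,r<c\beta_{k_i}\leq(1+1/k_i)\,k_{i-1}.
\]
By \eqref{eq-center}, the new fiber has dimension less than $k_i$. Start
from $\overline F$ and repeat this step, taking each new fiber very
general in the previous one. By Lemma~\ref{lem-transitive}, we arrive at
a $G$-fibration whose fiber $\overline C$ has dimension at most one and
is a center of cost $\gamma/\beta$ in $\overline F$. The map
$F\to\overline F$ is \'etale at general points. So the components of the
preimage of a center through a general point are centers of the
pulled-back divisor.

If $\overline C$ is a point, put $c'=0$. Otherwise let $C\subset F$ be
the corresponding curve, and put
\[
 c'=\frac1{\overline L\cdot\overline C}=\frac{|H\cap G_C|}{L\cdot C}.
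\]
We have $L\cdot C\geq\beta a_1$, and $C$ is not rational by assumption.
Using Lemma~\ref{lem-curve}, we obtain in both cases
\begin{equation}
\label{eq-last-cost}
 \beta c'\leq\min\{h/a_1,\ 2\gamma+6/a_1\}.
\end{equation}
By Lemma~\ref{lem-transitive}, a general point of $\overline C$ is a
center of cost $\gamma/\beta+c'+\varepsilon$ in $\overline F$, for every
$\varepsilon>0$. Its preimage in $F$ is a free $H$-orbit. Put
$\tau_H=\lfloor\gamma/\beta+c'\rfloor$. By Lemma~\ref{lem-nadel}, for
$j\geq\tau_H$ the space $H^0(F,-jK_F)$ surjects onto the regular
representation of $H$. In particular, $\tau_H\geq1$.

It remains to bound $\tau_H$ by means of \eqref{eq-last-cost}. If
$h\leq\sqrt{a_1}$, then
$\beta\tau_H\leq\gamma+a_1^{-1/2}\leq\Gamma/2$. If $h>\sqrt{a_1}$, then
$\beta\tau_H\leq3\gamma+6/a_1\leq(1-a_1^{-1/2})\Gamma$. In both cases
$\beta\tau_H\leq(1-1/h)\Gamma$.
\end{proof}

The group $G_F$ is nontrivial by \eqref{eq-large}. Let $\tau$ be the
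largest of the numbers $\tau_H$.

\begin{corollary}
\label{cor-finite}
The map given by $|-\tau K_F|$ is generically finite.
\end{corollary}

\begin{proof}
The relative linear system of $-\tau K_X$ over $S$ defines a
$G$-fibration finer than $X\to S$. Let $V$ be its fiber. The group $G_V$
acts trivially on the image of $F$, so it acts on $H^0(F,-\tau K_F)$ by
scalars. Lemma~\ref{lem-characters} shows that $G_V$ is trivial. Hence
$\dim V=0$ by \eqref{eq-large}.
\end{proof}

\subsection{Widths of Newton--Okounkov bodies}

\begin{proof}[Proof of Proposition~\ref{prop-rational}]
Consider any $G$-fibration finer than $X\to S$, with fibers of dimension
$k\geq1$. Fix $G_F$-eigenbases of the spaces $H^0(F,-jK_F)$ for
$j\leq\tau$. Let $V\subset F$ be a very general fiber, so that no
element of these bases vanishes on $V$. By Corollary~\ref{cor-finite},
there are eigensections $s_0,\ldots,s_k$ of $-\tau K_F$ such that the
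functions $s_i/s_0$, $1\leq i\leq k$, are algebraically independent on
$V$.

Extend the lexicographic monomial valuation in these functions to a rank
$k$ valuation $\nu$ of $\C(V)$. Its residue field is $\C$. The value
group $\Lambda$ of its restriction to $\C(V)^{G_V}$ is a lattice of rank
$k$. Let $\Delta\subset\Lambda\otimes\R$ be the Newton--Okounkov body,
with respect to $\nu$, of the ample $\Q$-divisor on $V/G_V$ induced by
$L$. Normalize the volume by $\Lambda$. Then, by \cite{KK},
\begin{equation}
\label{eq-okounkov}
 k!\vol\Delta=\frac{L^k\cdot V}{|G_V|}.
\end{equation}
If $s,s'$ belong to the eigenbasis of $H^0(F,-jK_F)$, then suitable
powers of them descend to $V/G_V$. Hence $\nu(s/s')\in j(\Delta-\Delta)$.

Let $u$ be a nonzero integral linear form on $\Lambda$. For a
$G_V$-semi-invariant function $f\in\C(V)^*$, the class of $u(\nu(f))$ in
$\Q/\Z$ depends only on the character $\chi_f$ of $f$. Every character
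of $G_V$ arises in this way. So there is $g\in G_V$ such that
\[
 \chi_f(g)=\exp\bigl(2\pi\sqrt{-1}\,u(\nu(f))\bigr)
 \qquad\text{for all such }f .
\]

If $g=1$, the numbers $u(\nu(s_i/s_0))$ are integers. They are not all
zero, since the vectors $\nu(s_i/s_0)$ span $\Lambda\otimes\R$. So the
width of $\Delta$ in the direction $u$ is at least
$1/\tau\geq\beta/\Gamma$.

If $g$ has order $h\geq2$, put $H=\langle g\rangle$. By
Lemma~\ref{lem-characters}, the eigenbasis of $H^0(F,-\tau_HK_F)$
contains sections $s'_1,\ldots,s'_h$ with distinct $g$-eigenvalues. Then
the numbers $u(\nu(s'_i/s'_1))$ are $h$ distinct elements of
$\frac1h\Z$. So the width in the direction $u$ is at least
$(1-1/h)/\tau_H\geq\beta/\Gamma$.

Now Lemma~\ref{lem-width} and \eqref{eq-okounkov} give
\[
 \left(\frac{L^k\cdot V}{|G_V|}\right)^{1/k}\geq\frac{\pi}{8\Gamma}\,\beta .
\]
Taking the infimum over all the fibrations, we get $\Gamma\geq\pi/8$.
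This contradicts Lemma~\ref{lem-numerical}.
\end{proof}

\section{Proof of the main results}
\label{sec-proofs}

\begin{proof}[Proof of Theorem~\ref{thm-main}]
Part (1) follows from part (2) with $b_i=d_i(G)$. We prove (2) by
induction on $n$, the case $n=0$ being trivial. We may assume that $X$
is projective, that the action is regular, and that
$b_1\geq\cdots\geq b_n$. Suppose that $|G|\geq b_1\cdots b_n$. We must
show that equality holds and that $G$ is linearizable.

Let $X\dashrightarrow B$ be a $G$-fibration with fiber $V$ and with
$r=\dim B<n$. The variety $B$ is rationally connected, and $G/G_V$ acts
faithfully on it. Invariant factors do not increase under passage to a
quotient. So by induction
\begin{equation}
\label{eq-base-one}
 |G/G_V|\leq b_1\cdots b_r .
\end{equation}

Let $H\subset G_V$ be cyclic. If $q=d_i(G/H)$, then $q(G/H)$ is
generated by $i-1$ elements, and hence $qG$ is generated by $i$
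elements. Thus $d_{i+1}(G)\leq d_i(G/H)$ for all $i$. Put
\[
 b_i'=b_{i+1}\,\frac{d_i(G/H)}{d_{i+1}(G)},\qquad 1\leq i\leq r .
\]
Then $b_i'\geq b_{i+1}$, so this collection is admissible. Also
$b_i'\geq d_i(G/H)\geq d_i(G/G_V)$. The product of the ratios
$d_i(G/H)/d_{i+1}(G)$ over all $i\geq1$ equals $d_1(G)/|H|$. By
induction,
\begin{equation}
\label{eq-base-two}
 |G/G_V|\leq b_1'\cdots b_r'\leq\frac{b_1\cdots b_{r+1}}{|H|}.
\end{equation}
Inequalities \eqref{eq-base-one} and \eqref{eq-base-two} give
\eqref{eq-large} for $a_i=b_{n+1-i}$.

By Proposition~\ref{prop-rational}, there is a $G$-fibration
$X\dashrightarrow B$ whose fiber $C$ is a rational curve. The abelian
group $G_C\subset\operatorname{PGL}_2(\C)$ has order at least $b_n>4$,
so it is cyclic. Apply \eqref{eq-base-two} with $r=n-1$ and $H=G_C$. We
get $|G|\leq b_1\cdots b_n$. Hence equality holds here and in
\eqref{eq-base-two}. By induction, $\C(B)=\C(y_1,\ldots,y_{n-1})$ with
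semi-invariant $y_i$.

The smooth model of the generic fiber is a conic over $\C(B)$. A
generator of $G_C$ has two geometric fixed points on it, with distinct
tangent eigenvalues $\zeta,\zeta^{-1}\in\C$. Therefore each of these
points is defined over $\C(B)$ and is preserved by $G$. Let $y$ be a
coordinate on the conic with its zero and pole at these points. The
space $\C(B)\cdot y$ is $G$-invariant, so it contains a nonzero
semi-invariant function $y_n$. Then $\C(X)=\C(y_1,\ldots,y_n)$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor-unique}]
The collection $d,\ldots,d$ is admissible. By
Theorem~\ref{thm-main}(1), a birational map $X\dashrightarrow\PP^n$
conjugates $G$ into the torus $(\C^*)^n$. The only subgroup of this
torus isomorphic to $(\Z/d)^n$ is its $d$-torsion subgroup.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor-bounds}]
Apply Theorem~\ref{thm-main}(2) with all $b_i$ equal to
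$\max\{\exp G,d(n)\}$. For $G=(\Z/d)^r$ with $d\geq d(n)$, this gives
$r\leq n$. Conversely, for $r\leq n$ the group embeds into
$(\C^*)^n\subset\Cr_n(\C)$.
\end{proof}

\end{document}
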